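\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\theoremstyle{plain}
	\newtheorem{thm}{Theorem}[section]
	\newtheorem{prp}[thm]{Proposition}
	\newtheorem{lem}[thm]{Lemma}
	\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
	\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
	\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\hq}{/\!/}

\begin{document}
\title{The finiteness obstruction of $H$-spaces and an application to homotopy pullbacks of $A_n$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$H$-space, finiteness obstruction, homotopy pullback, Bockstein spectral sequence, Reidemeister torsion}
\subjclass[2020]{55P45 (primary), 57Q12, 55P60, 57T05 (secondary)}
\begin{abstract}
We prove that every connected $H$-space with finitely generated integral homology is homotopy equivalent to a finite CW complex.
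This was conjectured for all $H$-spaces and proved by Notbohm for loop spaces.
We construct a model of the equivariant cochain complex of the universal cover at each prime, and glue the resulting trivializations of its determinant by a pullback over the rationals.
As an application, Zabrodsky mixing of $A_n$-spaces gives finite complexes for all fundamental groups.
\end{abstract}
\maketitle

\section{Introduction}
Wall \cite{Wal65} attached to a connected finitely dominated space $X$ with fundamental group $\pi$ a class $w(X)\in\tilde K_0(\Z\pi)$, the \textit{finiteness obstruction}.
It vanishes exactly when $X$ has the homotopy type of a finite CW complex.
Mislin \cite{Mis75}, \cite{Mis76} studied this class for nilpotent spaces.
Such a space is finitely dominated if and only if its total integral homology is finitely generated.
Its obstruction vanishes when $\pi$ is infinite, but it can be non-zero when $\pi$ is finite.
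Further restrictions on it were found by Mislin and Varadarajan \cite{MV79}.

It has been conjectured that the obstruction of an $H$-space always vanishes; see \cite{Mis95} and \cite{Not99}.
Notbohm \cite{Not99} proved this for loop spaces, and Bauer, Kitchloo, Notbohm and Pedersen \cite{BKNP04} went on to show that finite loop spaces are manifolds.
Both proofs rest on the theory of $p$-compact groups, and so require a classifying space.
They do not cover, for example, the $A_n$-spaces with $n<\infty$ produced by the mixing of Zabrodsky \cite{Zab70}.
To our knowledge, the conjecture has remained open for general $H$-spaces.
Our main purpose is to prove it (Section \ref{gluing}).

\begin{thm}\label{main}
Let $X$ be a connected $H$-space such that $\bigoplus_iH_i(X;\Z)$ is finitely generated.
Then $X$ is homotopy equivalent to a finite CW complex.
\end{thm}

Our proof resembles the scheme by which Tsutaya \cite{Tsu12} compares gauge groups.
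He writes the object as a homotopy pullback of its localizations, identifies each local piece with a convenient model, and glues the identifications after showing that rationally there is no room for them to disagree.
Our object is the cochain complex of the universal cover $\tilde X$.
The rational rigidity comes from the fact that the determinant of an exterior algebra on at least two generators has a canonical generator.
The use of local Reidemeister torsion to compute $w(X)$ goes back to the work of Mislin and Notbohm cited above.

The local models come from the next theorem, which takes the place of the maximal torus.
It is proved by means of an auxiliary $H$-space, itself a homotopy pullback (Section \ref{transgression}).
The \textit{rank} of $X$ is the number of generators of the exterior algebra $H^*(X;\Q)$.

\begin{thm}\label{local}
Let $X$ be as in Theorem \ref{main} and of rank $r$.
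Suppose that $\pi=\pi_1(X)$ is a product of $s\geq0$ non-trivial cyclic $p$-groups.
Then $r\geq s$, and there are classes $y_1,\ldots,y_r\in H^*(\tilde X;\Z_p)$ of odd degree which generate the algebra $H^*(\tilde X;\Z_p)/\tors$ and transgress in $\tilde X\to X\to B\pi$ to classes $\zeta_1,\ldots,\zeta_r$ with the following properties.
\begin{enumerate}
\item Each $\zeta_i$ is a polynomial in first Chern classes of characters of $\pi$.
\item There are generators $\chi_1,\ldots,\chi_s$ of the character group and powers $n_1,\ldots,n_s$ of $p$ such that $\zeta_i\equiv c_1(\chi_i)^{n_i}$ modulo $p$ and $|y_i|=2n_i-1$ for $i\leq s$.
\item For every $i$, either $|y_i|+1$ is twice a power of $p$ or $\zeta_i=0$.
\end{enumerate}
\end{thm}

The deep inputs are Browder's theorem on infinite implications and the theorem of Lin and Kane on even dimensional generators, both recalled in Section \ref{bockstein}.
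Section \ref{application} contains the application to mixing.
The question whether every finite $H$-space is homotopy equivalent to a manifold is not treated here.

\textbf{All spaces have the homotopy type of CW complexes, and no associativity is assumed of an $H$-space.}
The symbol $\Z_p$ denotes the $p$-adic integers, and $|x|$ the degree of $x$.

\section{Differential Hopf algebras}\label{hopf}
Fix a prime $p$.
A \textit{Hopf algebra} will be a finite dimensional, connected, associative and graded commutative $\F_p$-algebra $A$ with a multiplicative and counital coproduct $\Delta$, not necessarily coassociative.
We write $A^+$ for the augmentation ideal, $QA$ for the indecomposables, $\bar\Delta$ for the reduced coproduct and $P(A)\in\Z[t]$ for the Poincar\'e polynomial.

We use two standard facts \cite{MM65}, \cite{Kan88}.
First, $A$ is a tensor product of monogenic algebras.
In particular its top degree is spanned by one element $\omega(A)$, and $\omega(A)A^+=0$.
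Second, $A$ is free over any sub-Hopf algebra $D$, and $A\hq D=A/D^+A$ is a Hopf algebra with $P(A)=P(D)P(A\hq D)$.

By the first fact, $P(A)$ is a product of \textit{elementary factors}
\[
	1+t^n\quad(n\text{ odd}),\qquad 1+t^n+\cdots+t^{(p-1)n}\quad(n\text{ even}).
\]
We call $n$ the degree of the factor.
The factorization is unique, as one sees by looking at the lowest non-constant term.

\begin{dfn}
An integer is \textit{special} if it is of the form $2p^i$ with $i\geq0$.
Let $\nu(A)$ be the number of elementary factors of $P(A)$ of special degree.
Let $P^{\mathrm{sp}}(A)$ be the product of the elementary factors of those degrees $n$ for which $n+1$ is special.
\end{dfn}

Note that $\nu(A)=\nu(D)+\nu(A\hq D)$.

\begin{lem}\label{adjoin}
Let $D\subset A$ be a sub-Hopf algebra and $g\notin D$ an element with $\bar\Delta g\in D\otimes D$.
Then the subalgebra $D[g]$ is free over $D$ on $1,g,\ldots,g^{h-1}$ for some $h$, and $g$ is a non-zero primitive of $A\hq D$.
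If $\nu(A)=\nu(D)$, then $|g|$ is not special.
\end{lem}
\begin{proof}
The subalgebra $D[g]$ is a sub-Hopf algebra, and $D[g]\hq D$ is non-trivial and generated by the primitive $g$.
It injects into $A\hq D$ because $A$ is free over $D[g]$.
So $P(A\hq D)$ has an elementary factor of degree $|g|$.
\end{proof}

\begin{dfn}
Let $A$ be a differential Hopf algebra with differential $d$ of degree $+1$, and $F\subset A$ a sub-Hopf algebra generated by primitive cycles of degree $2$.
The pair $(A,F)$ is \textit{admissible} if $\nu(A)=\nu(F)$ and every element of $A$ of even degree is the sum of a cycle and a decomposable element.
\end{dfn}

For such a pair, let $F'$ be the image of $F$ in $H(A)$.
Since $F$ is generated by primitives of degree $2$, all its primitives have special degree, and the kernel $F\cap dA$ of $F\to F'$ is the ideal generated by a sub-Hopf algebra
\begin{equation}\label{kernel}
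	\F_p[z_1,\ldots,z_e]/(z_1^{h_1},\ldots,z_e^{h_e})\subset F
\end{equation}
with each $z_i$ primitive.
The following is a relative version of Browder's analysis of differential Hopf algebras \cite{Bro63a}.

\begin{prp}\label{page}
Let $(A,F)$ be admissible.
\begin{enumerate}
\item We have $\nu(H(A))=\nu(F')$.
\item Let $c_1,\ldots,c_e\in A$ satisfy $dc_i=z_i$, and let $b_1,\ldots,b_n$ be cycles of odd degree which are linearly independent in $QA$.
Then the classes of the cycles $c_iz_i^{h_i-1}$ and $b_l$ are linearly independent in $QH(A)$.
\item Suppose $F=\F_p$.
Then $P(A)$ and $P(H(A))$ have the same number of elementary factors of odd degree, and $P^{\mathrm{sp}}(A)=P^{\mathrm{sp}}(H(A))$.
The polynomial $(P(A)-P(H(A)))/(1+t)$ is divisible by $P^{\mathrm{sp}}(A)$, and it vanishes at $t=-1$ if there are at least two factors of odd degree.
\end{enumerate}
\end{prp}
\begin{proof}
We build a chain of $d$-stable sub-Hopf algebras from $F$ to $A$.
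Suppose that $B\neq A$ has been reached, and let $m$ be the lowest degree in which $B$ and $A$ differ.
Every $g$ of degree $m$ has $\bar\Delta g\in B\otimes B$.

If $m$ is even, admissibility gives a cycle $g\notin B$ of degree $m$.
We call the passage from $B$ to $B[g]$ for an even dimensional cycle $g$ with $\bar\Delta g\in B\otimes B$ an \textit{even step}.
If $m$ is odd, choose $g\notin B$ of degree $m$.
The elements $dg$ and $g^2$ are even dimensional cycles with reduced coproducts in $B\otimes B$, so we may first adjoin them by even steps.
We then pass from $B$ to $B[g]=B\oplus Bg$, which we call an \textit{odd step}.

In each odd degree we adjoin first the $b_l$, then the $c_i$, and then other elements.
No $b_l$ lies in $B$ when its turn comes, by independence in $QA$.
Let $F_B$ be the image of $F$ in $H(B)$.
We prove by induction:
\begin{itemize}
\item[(a)] the kernel of $F\to F_B$ is generated by those $z_i$ for which $c_i$ has been adjoined;
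\item[(b)] $\nu(H(B))=\nu(F_B)$;
\item[(c)] the odd part of $QH(B)$ has a basis consisting of one class $g'$, defined below, for each odd step so far.
\end{itemize}
By (a), no $c_i$ lies in $B$ when its turn comes either.

In an even step, $|g|$ is not special by Lemma \ref{adjoin}, and $H(B[g])$ is free over $H(B)$ on $1,g,\ldots,g^{h-1}$.
It is obtained from $H(B)$ by adding one generator and one relation, both of even degree.
So (a), (b) and (c) persist.

In an odd step, the class $\zeta=[dg]\in H(B)$ is primitive, because $\bar\Delta dg=d\bar\Delta g$.
Let $h$ be its height, with $h=1$ if $\zeta=0$.
As $H(B)$ is free over $\F_p[\zeta]/(\zeta^h)$, the annihilator of $\zeta$ is generated by $\zeta^{h-1}$.
The long exact sequence of $B\subset B[g]$ then shows that $H(B[g])$ is free over $H(B)/(\zeta)$ on $1$ and
\[
	g'=[\,g(dg)^{h-1}-u\,],
\]
where $u\in B$ satisfies $du=(dg)^h$.
We take $u=0$ if $(dg)^h=0$.
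The only new generator is $g'$ and the new relations have even degree, so (c) persists.
For (a) and (b) there are three cases.

If $g=b_l$, then $\zeta=0$ and $g'=[b_l]$.

If $g=c_i$, then $\zeta=[z_i]$ has height $h_i$ by (a), so $g'=[c_iz_i^{h_i-1}]$.
Since $H(B)$ is free over $F_B$, the new image of $F$ is $F_B/(\zeta)$, and both sides of (b) drop by the same amount.

Let $g$ be any other element.
Suppose first that $|\zeta|$ is special.
By (b) and Lemma \ref{adjoin}, $\zeta=[f]$ with $f\in F$.
Then $f\in F\cap dA$ lies in the ideal generated by the $z_i$ with $|c_i|\leq|g|$.
All these $c_i$ have been adjoined, so $\zeta=0$.
Suppose next that $|\zeta|$ is not special.
Then $F_B\to H(B)/(\zeta)$ is injective.
Otherwise its kernel would contain a non-zero primitive, of special degree, and this would be a multiple of a power of $\zeta$ by Lemma \ref{adjoin}, which is impossible for degree reasons.
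In both situations (a) and (b) persist.

Taking $B=A$ gives (1) and (2).
For (3), follow the polynomial $P(H(B))P(A\hq B)$, which moves from $P(A)$ to $P(H(A))$.
It changes only in odd steps with $\zeta\neq0$.
There $n=|\zeta|$ is not special, and the change is
\[
	R\cdot(1+t^{n-1})(1+t^n+\cdots+t^{(h-1)n})\ \longmapsto\ R\cdot(1+t^{hn-1}),
\]
where $R$ is the product of the remaining factors.
The difference of the two sides is $R\cdot(1+t)\sum_{i=1}^{h-1}t^{in-1}$.
Neither $n$ nor $hn$ is special, so $R$ contains $P^{\mathrm{sp}}(A)$.
It also contains all but one of the factors of odd degree.
\end{proof}

\section{The Bockstein spectral sequence}\label{bockstein}
Let $Y$ be a connected $H$-space with finitely generated homology.
The pages $(A^j(Y),d_j)$ of its mod $p$ cohomology Bockstein spectral sequence are differential Hopf algebras, with $A^1(Y)=H^*(Y;\F_p)$.
By the theorem of Hopf and Borel, $H^*(Y;\Z_p)/\tors$ is an exterior algebra on generators of odd degree, and its reduction mod $p$ is $A^\infty(Y)$.

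Let $\tilde\beta$ be the Bockstein homomorphism from $\F_p$ to $\Z_p$ coefficients.
A mod $p$ class $a$ survives to page $j$ if and only if $\tilde\beta a=p^{j-1}w$ for some $w$, and then $d_j[a]=[w]$.
A $\Z_p$-class vanishes on page $j$ if and only if it is the sum of a multiple of $p$ and a class killed by $p^{j-1}$.

We quote two theorems, neither of which assumes associativity.

\begin{thm}[Browder \cite{Bro61}]\label{browder}
Let $Y$ be as above, and let $d$ be the top degree of $H^*(Y;\Q)$.
\begin{enumerate}
\item We have $H^d(Y;\Z)\cong\Z$ and $H^i(Y;\Z)=0$ for $i>d$.
\item On no page of the homology Bockstein spectral sequence is a non-zero primitive of even degree a boundary.
Dually, every element of $A^j(Y)$ of even degree is the sum of a $d_j$-cycle and a decomposable element.
\end{enumerate}
\end{thm}

\begin{thm}[Lin \cite{Lin76}, \cite{Lin82}, Kane \cite{Kan86}]\label{linkane}
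Let $Y$ be a simply connected $H$-space with finitely generated homology.
For $p$ odd, $QH^{2n}(Y;\F_p)=0$ unless $n=lp+1$ with $l\geq1$.
For $p=2$, $QH^{2n}(Y;\F_2)=0$ for all $n$.
\end{thm}

We use Theorem \ref{linkane} only through its consequence
\begin{equation}\label{nu}
	\nu(H^*(Y;\F_p))=0.
\end{equation}

\textit{Until the end of Section \ref{models}, $X$ is as in Theorem \ref{local}.}
It is finitely dominated \cite{Mis76}, so $\tilde X$ is an $H$-space with finitely generated homology.
The group $\pi$ acts on $\tilde X$ by maps homotopic to the identity.
Hence $\tilde X$ has the same rank $r$ and the same top degree $d$ as $X$.

Embed $\pi$ factor by factor in the torus $T=(S^1)^s$, and let $q:X\to B\pi\to BT$ be the resulting $H$-map.
Define $X'$ by the homotopy pullback square
\[
	\xymatrix{
		X' \ar[r] \ar[d] & X \ar[d]^-{q} \\
		\ast \ar[r] & BT.
	}
\]
Then $X'$ is an $H$-space \cite[Theorem 4.4]{Tsu12}.
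It is equivalent to $\tilde X\times_\pi T$, so it has fundamental group $\Z^s$ and universal cover $\tilde X$.
Multiplying loops which represent a basis of $\Z^s$ gives
\begin{equation}\label{split}
	X'\simeq(S^1)^s\times\tilde X.
\end{equation}

Put $A^j=A^j(X)$ and $H=H^*(X;\Z_p)$.
Let $M\subset H$ be the image of $H^*(BT;\Z_p)=\Z_p[x_1,\ldots,x_s]$, and $F^j$ the image of $M$ in $A^j$.
The $x_i$ are primitive, and they are linearly independent in $A^1$.
So there are integral linear forms $\ell_1,\ldots,\ell_s$ in the $x_i$, independent mod $p$, and powers $n_i\geq p$ of $p$ such that
\[
	F^1=\F_p[\ell_1,\ldots,\ell_s]/(\ell_1^{n_1},\ldots,\ell_s^{n_s}).
\]

\begin{lem}\label{em}
The algebra $A^1\hq F^1$ injects into $H^*(X';\F_p)$.
If $\bar y_i\in H^*(X';\F_p)$ transgresses to $\ell_i^{n_i}$, then $H^*(X';\F_p)$ is free over $A^1\hq F^1$ on the square-free monomials in $\bar y_1,\ldots,\bar y_s$.
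Moreover, $(A^j,F^j)$ is admissible for every $j$.
\end{lem}
\begin{proof}
As $A^1$ is free over $F^1$, the Eilenberg--Moore spectral sequence of the above square begins with
\[
	\mathrm{Tor}_{\F_p[x_1,\ldots,x_s]}(\F_p,A^1)=(A^1\hq F^1)\otimes\Lambda(e_1,\ldots,e_s),
\]
where $e_i\in\mathrm{Tor}_1$ corresponds to the relation $\ell_i^{n_i}$ and is represented by $\bar y_i$.
This algebra is generated by $\mathrm{Tor}_0$ and $\mathrm{Tor}_1$, so the spectral sequence collapses.
The first two assertions follow.
By \eqref{nu} and \eqref{split} we get $\nu(A^1\hq F^1)=0$, that is, $\nu(A^1)=\nu(F^1)$.
Now use Theorem \ref{browder} (2) and Proposition \ref{page} (1) inductively.
\end{proof}

\begin{lem}\label{pure}
We have $M\cap p^aH=p^aM$ for all $a\geq0$.
\end{lem}
\begin{proof}
Suppose not, and let $2n>0$ be the lowest degree in which this fails.
In that degree, choose $g\in(M\cap p^aH)\setminus p^aM$ with $a$ as large as possible.
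This can be done because $M^{2n}$ is finite and $H$ is finitely generated.
Write $g=p^aw$.

In lower degrees $M$ is pure in $H$, hence a direct summand.
So $\bigoplus_{0<l<n}M^{2l}\otimes M^{2n-2l}$ is a direct summand of $H^{2n}(X\wedge X;\Z_p)$.
It contains $\bar\Delta g=p^a\bar\Delta w$, and therefore $\bar\Delta g=p^ag'$ for some $g'$ in this summand.

If $n$ is not a power of $p$, choose $0<l<n$ with $\binom nl$ prime to $p$.
For a homogeneous polynomial of degree $n$ in primitive variables, multiplying out the $(l,n-l)$-component of the coproduct gives $\binom nl$ times the polynomial.
Hence $\binom nlg\in p^aM$, a contradiction.

If $n$ is a power of $p$, observe that $\bar\Delta w-g'$ is killed by $p^a$ and so vanishes on page $a+1$.
Thus the reduced coproduct of $[w]\in A^{a+1}$ lies in $F^{a+1}\otimes F^{a+1}$.
Since $2n$ is special, Lemmas \ref{adjoin} and \ref{em} give $[w]\in F^{a+1}$.
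This means $w=m+pw'+w''$ with $m\in M$ and $p^aw''=0$.
Then $g-p^am\in M\cap p^{a+1}H$, and it lies in $p^{a+1}M$ by the maximality of $a$.
Again $g\in p^aM$, a contradiction.
\end{proof}

\begin{dfn}
A class $a\in H^*(X;\F_p)$ of odd degree is \textit{polynomial} if $\tilde\beta a\in M$.
Let $L^j\subset A^j$ be the set of elements represented by polynomial classes surviving to page $j$.
\end{dfn}

Each $L^j$ is an $F^j$-module and contains the reductions of all $\Z_p$-classes of odd degree.

\begin{lem}\label{killers}
We have $d_jL^j=F^j\cap d_jA^j$.
\end{lem}
\begin{proof}
If a polynomial class $a$ survives to page $j$, then $\tilde\beta a\in M\cap p^{j-1}H=p^{j-1}M$, so $d_j[a]\in F^j$.
Conversely, let $m\in M$ represent a $d_j$-boundary.
Then $p^jm\in p^{j+1}H$, so $p^jm=p^{j+1}m'$ with $m'\in M$.
The element $p^{j-1}(m-pm')$ is killed by $p$ and thus equals $\tilde\beta a$ for some $a$.
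This $a$ is polynomial and $d_j[a]=[m]$.
\end{proof}

\begin{prp}\label{top}
There are polynomial classes $a_1,\ldots,a_r$ such that $\omega(F^1)a_1\cdots a_r$ is a non-zero element of $H^d(X;\F_p)$.
For each $l$, either $|a_l|+1$ is special or $a_l$ is the reduction of a $\Z_p$-class.
\end{prp}
\begin{proof}
We show the following by induction on $j$.
\begin{itemize}
\item[$(*)_j$] There are polynomial classes $a_1,\ldots,a_n$, with each $|a_l|+1$ special, such that $\omega(F^1)a_1\cdots a_n$ survives to page $j$ and represents a non-zero scalar multiple of $\omega(F^j)b_1\cdots b_n$, where $b_1,\ldots,b_n\in L^j$ are linearly independent in $QA^j$.
\end{itemize}
For $j=1$ take $n=0$.
Assume $(*)_j$.
Write $F=F^j$ and $J=F\cap d_jA^j$, and let $z_1,\ldots,z_e$ be as in \eqref{kernel}.
They form a basis of $J/F^+J$.

By Lemma \ref{killers}, we can choose homogeneous $b_{n+1},\ldots,b_{n'}\in L^j$ whose boundaries form a basis of a complement to the span of $d_jb_1,\ldots,d_jb_n$ in $J/F^+J$.
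These boundaries have special degrees.
Append polynomial classes representing $b_{n+1},\ldots,b_{n'}$ to the list of the $a_l$.

The elements $d_jb_l$ now generate $J$.
So there are $F$-linear combinations $c_1,\ldots,c_e$ of the $b_l$ with $d_jc_i=z_i$.
The kernel of the map from the span of $b_1,\ldots,b_{n'}$ to $J/F^+J$ lies in the span of $b_1,\ldots,b_n$.
Take a homogeneous basis of this kernel and correct it by $F^+$-multiples of the $c_i$.
We obtain cycles $b'_1,\ldots,b'_{n'-e}\in L^j$ which are linearly independent in $QA^j$.
The matrix expressing the $c_i$ and $b'_l$ in terms of the $b_l$ is invertible modulo $F^+$.
Therefore, up to a non-zero scalar,
\[
	\omega(F)b_1\cdots b_{n'}=\omega(F)\prod_ic_i\prod_lb'_l .
\]
Here we use $\omega(F)F^+=0$ and the fact that elements of odd degree square to zero.
For $p=2$ the latter holds when $j\geq2$, since $a^2=Sq^1Sq^{|a|-1}a$ for $|a|$ odd.
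When $j=1$ we have $n=0$, so we can choose $b_i=c_i$ and the equality is trivial.

Write $\omega(F)=\omega'\prod_iz_i^{h_i-1}$, where $\omega'\in F$ maps to a non-zero multiple of $\omega(F^{j+1})$.
The right hand side becomes the product of $\omega'$ with the cycles $c_iz_i^{h_i-1}$ and $b'_l$.
Their classes lie in $L^{j+1}$ and are linearly independent in $QA^{j+1}$ by Proposition \ref{page} (2).
This is $(*)_{j+1}$.

For large $j$, $A^j$ is an exterior algebra on $r$ generators and $F^j=\F_p$.
Complete $b_1,\ldots,b_n$ to a system of generators by reductions of $\Z_p$-classes, and append these to the list of the $a_l$.
The resulting product is non-zero in degree $d$ of $A^j$, hence also of $A^1$.
\end{proof}

\section{Transgressive generators}\label{transgression}
Recall that a class $y$ in the cohomology of the fiber of $E\to B$ \textit{transgresses} to $\zeta\in H^*(B)$ if some class in $H^{|y|+1}(B,E)$ restricts both to $\zeta$ and to the coboundary of $y$.

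\begin{proof}[Proof of Theorem \ref{local}]
We first find $r+s$ transgressive $\Z_p$-classes for $X'\to X\to BT$.

The class $q^*\ell_i^{n_i}$ is divisible by $p$.
By Lemma \ref{pure} there is a polynomial $f_i$ with $q^*(\ell_i^{n_i}-pf_i)=0$.
So some $y_i\in H^{2n_i-1}(X';\Z_p)$ transgresses to $\ell_i^{n_i}-pf_i$, for $1\leq i\leq s$.

Let $a_l$ be as in Proposition \ref{top}, with $\tilde\beta a_l=q^*f$ for a polynomial $f$.
Represent $f$ by a cocycle, and lift $a_l$ to a $\Z_p$-cochain $c$ with $\delta c=p\,q^*f$.
The restriction of $c$ to $X'$ represents a class $y_{s+l}$ which transgresses to $pf$ and reduces to the restriction of $a_l$.
We take $f=0$ if $a_l$ is the reduction of a $\Z_p$-class.

By Proposition \ref{top}, $a_1\cdots a_r$ spans the top degree of $A^1\hq F^1$.
By Lemma \ref{em}, $y_1\cdots y_{s+r}$ is then non-zero mod $p$ in the top degree of $X'$.
Since $H^*(X';\Z_p)/\tors$ is an exterior algebra on $r+s$ generators, the $y_i$ generate it.
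By \eqref{split}, exactly $s$ of them have degree $1$, and these are not among $y_1,\ldots,y_s$.
Discard them, renumber the others, and restrict along the map of fibrations induced by $B\pi\to BT$.
We obtain $r$ generators of $H^*(\tilde X;\Z_p)/\tors$ with the stated properties, where $\chi_i$ is the character corresponding to $\ell_i$.
\end{proof}

\begin{cor}\label{order}
The order of $\pi$ is at most $p^r$.
In particular, if $r=s$, then $\pi\cong(\Z/p)^s$.
\end{cor}
\begin{proof}
Let $Q$ and $\tilde Q$ be the indecomposables of $H^*(-;\Z_p)/\tors$ for $X$ and $\tilde X$.
They are free of rank $r$.
The index of $Q$ in $\tilde Q$ is the degree of the covering, which is $|\pi|$.
So it suffices to show $py_i\in Q$.

Let $\psi$ be a $p$-th power map of $X$.
It covers multiplication by $p$ on $B\pi$, and it acts on $\tilde Q$ by $p$.
Let $|y_i|=2n-1$, so that $n\geq2$, and let $\hat y\in H^{2n}(B\pi,X;\Z_p)$ exhibit the transgression of $y_i$.
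As $\zeta_i$ is a polynomial of degree $n$ in first Chern classes, $\psi^*\hat y-p^n\hat y$ vanishes in $H^{2n}(B\pi;\Z_p)$.
So it comes from a class of $X$, whose image in $\tilde Q$ is $(p-p^n)y_i$.
\end{proof}

\section{Determinants and local models}\label{models}
We use the determinant functor of Knudsen and Mumford \cite{KM76}, with their sign conventions.
It assigns an invertible module $\det D$ to a perfect complex $D$ over a commutative ring.
It takes quasi-isomorphisms to isomorphisms and short exact sequences to tensor products, and it commutes with base change.
The determinant of an acyclic complex has a canonical generator.
Over a product of fields, $\det D=\det H(D)$, and an acyclic $\Z/2$-graded complex also determines a generator of its determinant, multiplicatively in short exact sequences.

\begin{dfn}
Let $D$ be a bounded complex of finitely generated modules over a finite product of fields of characteristic $0$.
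An \textit{odd structure} on $D$ is an endomorphism $\epsilon$ of odd degree such that $\epsilon^2=d\epsilon+\epsilon d=0$ and $(H(D),\epsilon)$ is acyclic.
The $\Z/2$-graded complex $(D,d+\epsilon)$ is then acyclic.
We denote the resulting generator of $\det D$ by $\theta(D,\epsilon)$.
\end{dfn}

If $D$ is acyclic, $\theta(D,\lambda\epsilon)$ is a polynomial in $\lambda$ with no zeros over the algebraic closure.
So it equals the canonical generator $\theta(D,0)$.
Applying this to mapping cones, we see that quasi-isomorphisms commuting with $\epsilon$ preserve $\theta$.
The next lemma is the rational rigidity mentioned in the introduction.

\begin{lem}\label{canonical}
Let $\Lambda$ be an exterior algebra on $r\geq2$ generators of odd degree over a field of characteristic $0$.
For an odd element $y\in\Lambda$ which is not decomposable, let $\theta_y\in\det\Lambda$ be the generator defined by the acyclic differential $y\cdot(-)$.
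Then $\theta_y$ does not depend on $y$.
\end{lem}
\begin{proof}
Extend scalars to an algebraically closed field.
Then $y\mapsto\theta_y$ is a regular function without zeros on the complement of a linear subspace of codimension $r\geq2$ in $\Lambda^{\mathrm{odd}}$.
It extends to a polynomial whose zero set contains no hypersurface, so it is constant.
\end{proof}

Now put $R=\Z_p\pi$, which is a local ring.
All complexes below are represented by bounded complexes of $R$-lattices, and $\otimes$ is taken over $\Z_p$ with the diagonal action.
Such a complex is perfect if and only if its reduction mod $p$ is perfect over $\F_p\pi$.
For a perfect $D$ and an odd structure $\epsilon$ on $D\otimes\Q$, let
\[
	\tau(D,\epsilon)\in(\Q_p\pi)^\times/R^\times
\]
be the ratio of $\theta(D\otimes\Q,\epsilon)$ to a generator of $\det D$.
It is multiplicative in short exact sequences compatible with $\epsilon$.
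Applying this to the cone of the identity shows that a shift inverts $\tau$.
If $D\otimes\Q$ is acyclic, we write $\tau(D)$ for $\tau(D,0)$.

Let $C=C^*(\tilde X;\Z_p)$, regarded as an object of the derived category of $R$.
It is perfect since $X$ is finitely dominated, and it has a unit $\Z_p\to C$ and a cup product $C\otimes C\to C$.
For $r\geq2$, Lemma \ref{canonical} gives a canonical generator $\theta_X$ of $\det(C\otimes\Q)=\det H^*(\tilde X;\Q_p)$, where the determinant is taken over $\Q_p\pi$.
The goal of this section is the following.

\begin{thm}\label{generates}
If $r\geq2$, then $\theta_X$ generates $\det C$ over $R$.
\end{thm}

Take $y_i$ and $\zeta_i$ as in Theorem \ref{local}, and put $m_i=|y_i|$.
Let $E_i$ be the cone of $\zeta_i:\Z_p[-m_i-1]\to\Z_p$, and put $E=E_1\otimes\cdots\otimes E_r$.
Tensor products of this kind were studied by Benson and Carlson \cite{BC94}.
Since $y_i$ transgresses to $\zeta_i$, the unit extends to a map $E_i\to C$ sending the two generators of cohomology to $1$ and $y_i$.
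Multiplying these maps gives $\iota:E\to C$.

\begin{lem}\label{retract}
The map $\iota$ splits: $C\simeq E\oplus W$, where $W$ is perfect and $H^*(W)\cong H^*(\tilde X;\Z_p)_{\tors}$.
\end{lem}
\begin{proof}
By Theorem \ref{browder} (1), the projection onto the top cohomology is an equivariant map $C\to\Z_p[-d]$.
The composite $C\otimes E\to C\otimes C\to C\to\Z_p[-d]$ has an adjoint $C\to E^\vee[-d]$.
Its composite with $\iota$ induces the cup product pairing on the square-free monomials in the $y_i$.
These monomials form a basis of the exterior algebra $H^*(\tilde X;\Z_p)/\tors$, so the pairing is unimodular.
Hence $E\to E^\vee[-d]$ is a quasi-isomorphism.
\end{proof}

We treat the two summands separately.
Each $E_i\otimes\Q$ is the sum of its cohomology and a contractible complex.
Let $\epsilon_i$ be the odd structure on it which sends $1$ to $y_i$ and vanishes on $y_i$ and on the contractible part.
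It extends to tensor products having $E_i$ as a factor.
On $H^*(E\otimes\Q)=H^*(\tilde X;\Q_p)$ it is multiplication by $y_i$.
Thus, for every $i$,
\begin{equation}\label{product}
	\theta_X=\theta(E\otimes\Q,\epsilon_i)\otimes\theta(W\otimes\Q,0).
\end{equation}

\begin{prp}\label{freepart}
If $r\geq2$, then $\tau(E,\epsilon_1)=1$.
\end{prp}
\begin{proof}
Write $E=E'\otimes E_r$, where $E'=E_1\otimes\cdots\otimes E_{r-1}$ carries $\epsilon_1$.
For $i\leq s$, let $\Sigma_i$ be the unit sphere of $\chi_i^{\oplus n_i}$.
Its cochain complex is the cone of the Euler class $c_1(\chi_i)^{n_i}$, so it agrees with $E_i$ modulo $p$.
The group $\pi$ acts freely on $\Sigma_1\times\cdots\times\Sigma_s$, since the $\chi_i$ generate the character group.

Suppose $r>s$.
Then $E_1\otimes\cdots\otimes E_s$ is perfect, and so is $E'$.
The complex $E_r$ is an extension of $\Z_p[-m_r]$ by $\Z_p$, with $m_r$ odd.
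Hence $\tau(E,\epsilon_1)=\tau(E',\epsilon_1)\tau(E',\epsilon_1)^{-1}=1$.

Suppose $r=s$.
By Corollary \ref{order}, $\pi$ is elementary abelian, so $\zeta_r=c_1(\chi_r)^{n_r}$ exactly.
Thus $E_r$ is the cellular cochain complex of $\Sigma_r$, which has one copy of $U=\Z_p[\pi/\ker\chi_r]$ in each degree $0,1,\ldots,2n_r-1$.
The complex $E'\otimes U$ is perfect, because $\pi$ acts freely on $\Sigma_1\times\cdots\times\Sigma_{r-1}\times\pi/\ker\chi_r$.
So $\tau(E,\epsilon_1)$ is the product of $n_r$ copies of $\tau(E'\otimes U,\epsilon_1)$ and $n_r$ copies of its inverse.
\end{proof}

\begin{prp}\label{torsionpart}
If $r\geq2$, then $\tau(W)=1$.
\end{prp}
\begin{proof}
For a complex $D$, let $D_0$ be its underlying complex with the trivial action.
Let $S$ be the tensor product of those $E_i$ for which $m_i+1$ is special.
The other $\zeta_i$ vanish, so $S$ is a retract of $E$ and hence of $C$.
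In particular $S$ is perfect.
We compute $S\otimes W$ in two ways.

Each $\zeta_i$ is sent to zero by the unit of $C$.
So $\zeta_i\otimes\mathrm{id}$ vanishes on $C$, and on its retract $W$.
It follows that
\begin{equation}\label{first}
	S\otimes W\simeq S_0\otimes W.
\end{equation}

The multiplication of $\tilde X$ is equivariant when $\pi$ acts only on the first factor of $\tilde X\times\tilde X$.
So it induces a map $\mu^*:C\to C\otimes C_0$.
Consider the composite
\[
	S\otimes W\longrightarrow C\otimes C\xrightarrow{1\otimes\mu^*}C\otimes C\otimes C_0\xrightarrow{\cup\otimes1}C\otimes C_0\longrightarrow S\otimes W_0,
\]
in which the outer maps are the inclusions and the retractions.
In mod $p$ cohomology, it sends $a\otimes b$ to $a\otimes b$ plus terms whose first factor has degree greater than $|a|$.
Hence
\begin{equation}\label{second}
	S\otimes W\simeq S\otimes W_0.
\end{equation}

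The category of perfect $R$-complexes has the Krull--Schmidt property, since it is idempotent complete and its morphism groups are finitely generated $\Z_p$-modules.
Let $\mathcal K$ be its Grothendieck group with respect to direct sums.
It is a free $\Z[t^{\pm1}]$-module, where $t$ acts by the shift $[-1]$.

Let $Z_k$ be the complex $\Z_p\xrightarrow{p^k}\Z_p$ in degrees $0$ and $1$, and put $\tilde A^k=A^k(\tilde X)$.
The complex $W_0$ is a sum of shifts of the $Z_k$, with multiplicities given by the polynomials
\[
	Q_k=\frac{P(\tilde A^k)-P(\tilde A^{k+1})}{1+t}.
\]
The Poincar\'e polynomial of $S_0$ is $P^{\mathrm{sp}}=P^{\mathrm{sp}}(\tilde A^\infty)$.
So \eqref{first} and \eqref{second} give
\[
	P^{\mathrm{sp}}\cdot[W]=\sum_kQ_k\cdot[S\otimes Z_k]\quad\text{in }\mathcal K.
\]
Lemma \ref{em}, applied to $\tilde X$, shows that the pairs $(\tilde A^k,\F_p)$ are admissible.
By Proposition \ref{page} (3), each $Q_k$ is divisible by $P^{\mathrm{sp}}$ and $Q_k(-1)=0$.
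Since $\mathcal K$ is free, we may cancel:
\[
	[W]=\sum_k(Q_k/P^{\mathrm{sp}})\cdot[S\otimes Z_k].
\]

Now $\tau$ is a homomorphism on the submodule of $\mathcal K$ spanned by the rationally acyclic complexes, and it takes multiplication by $t$ to inversion.
Moreover $\tau(S\otimes Z_k)=p^{\pm k\chi(S)}$, where $\chi(S)$ is the Euler characteristic of $S$ over $R$.
If $S$ has at least one tensor factor, then $\chi(S)=0$.
If it has none, then $P^{\mathrm{sp}}=1$ and we use $Q_k(-1)=0$.
In either case $\tau(W)=1$.
\end{proof}

Theorem \ref{generates} follows from \eqref{product} and Propositions \ref{freepart} and \ref{torsionpart}.

\section{Gluing the local trivializations}\label{gluing}
We now drop the assumption on the fundamental group.

\begin{proof}[Proof of Theorem \ref{main}]
The space $X$ is nilpotent, so it is finitely dominated \cite{Mis76}, and $\pi=\pi_1(X)$ is a finitely generated abelian group.
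If $\pi$ is infinite, then $w(X)=0$ by \cite{Mis75}.
If $X$ has rank $0$, it is contractible by Theorem \ref{browder} (1).
If $X$ has rank $1$, it is homotopy equivalent to $S^1$, $S^3$, $S^7$, $\mathbb RP^3$ or $\mathbb RP^7$ by a theorem of Browder \cite{Bro63b}.
So assume that $\pi$ is finite and that the rank is at least $2$.

Let $C_\Z=C^*(\tilde X;\Z)$.
This is the $\Z\pi$-dual of the chain complex of $\tilde X$, so $w(X)=0$ if and only if $[C_\Z]=0$ in $\tilde K_0(\Z\pi)$.
The ring $\Z\pi$ is commutative, Noetherian, connected and of dimension one.
Hence the determinant is an isomorphism $\tilde K_0(\Z\pi)\to\mathrm{Pic}(\Z\pi)$, and it remains to find a generator of $L=\det C_\Z$.

This module is the pullback in the square
\[
	\xymatrix{
		L \ar[r] \ar[d] & \prod_pL\otimes\Z_p \ar[d] \\
		L\otimes\Q \ar[r] & \prod_pL\otimes\Q_p.
	}
\]
Lemma \ref{canonical} gives a generator $\theta$ of $L\otimes\Q=\det H^*(\tilde X;\Q)$.
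We claim that $\theta$ generates $L\otimes\Z_p$ for every prime $p$.

Write $\pi=\pi_p\times\pi'$, where $\pi_p$ is the $p$-primary part.
The averaging idempotent of $\pi'$ gives a splitting $\Z_p\pi=\Z_p\pi_p\times R'$.
As $\pi'$ acts trivially on the cohomology of $\tilde X$, the $R'$-component of $C_\Z\otimes\Z_p$ is acyclic, and there $\theta$ is the canonical generator.
The other component is the complex $C$ of Section \ref{models} for the covering space $Y=\tilde X/\pi_p$.
This is an $H$-space with finitely generated homology and fundamental group $\pi_p$.
The element $\theta$ was defined by a rational class and $\theta_Y$ by a $p$-adic one, but they agree on this component by Lemma \ref{canonical} over $\Q_p$.
So the claim follows from Theorem \ref{generates}.

By the pullback square, $\theta$ lies in $L$.
It generates $L$ because it does so at every prime.
\end{proof}

\section{An application to homotopy pullbacks of $A_n$-spaces}\label{application}
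A simply connected space with finitely generated homology is homotopy equivalent to a finite complex, so mixing simply connected finite $A_n$-spaces raises no question of finiteness.
Theorem \ref{main} removes the condition on the fundamental group.

\begin{cor}\label{mixing}
Let $n\geq2$, and let $X_1$ and $X_2$ be connected $A_n$-spaces with finitely generated homology.
Let $\mathcal P\sqcup\mathcal P'$ be a partition of the primes, and let
\[
	(X_1)_{\mathcal P}\longrightarrow K\longleftarrow(X_2)_{\mathcal P'}
\]
be $A_n$-maps which are rationalizations.
Then their homotopy pullback is an $A_n$-space with the homotopy type of a finite CW complex.
\end{cor}
\begin{proof}
The homotopy pullback $X$ is an $A_n$-space by \cite[Theorem 4.4]{Tsu12}.
It is connected, with $X_{\mathcal P}\simeq(X_1)_{\mathcal P}$ and $X_{\mathcal P'}\simeq(X_2)_{\mathcal P'}$.
Thus the localizations of its total homology at $\mathcal P$ and at $\mathcal P'$ are finitely generated over $\Z_{\mathcal P}$ and $\Z_{\mathcal P'}$.
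So the total homology is finitely generated, and Theorem \ref{main} applies.
\end{proof}

\begin{cor}
A space dominated by a connected finite $H$-space, for instance by a compact connected Lie group, is homotopy equivalent to a finite CW complex.
\end{cor}
\begin{proof}
A homotopy retract of a connected $H$-space with finitely generated homology is again such an $H$-space.
\end{proof}

\end{document}
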